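\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=27truemm]{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Oo}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sgn}{\mathrm{sgn}}
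\newcommand{\disc}{\mathrm{disc}}
\newcommand{\ab}{|\cdot|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The outer automorphism in Arthur's multiplicity formula]
{On the outer automorphism in Arthur's multiplicity formula\\ for even orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arthur's multiplicity formula for $\SO_{2n}$ and the formula of Atobe and Gan for $\Oo_{2n}$ determine an automorphic representation of $\SO_{2n}$ only up to an outer automorphism chosen separately at each place. We remove this ambiguity at all unramified places, for every Arthur parameter and every quadratic space of even dimension: the Satake parameters are given by a product formula, up to one global sign. We deduce a refined multiplicity formula, a rigidity theorem, and the weak endoscopic transfer from $\SO_{2a}\times\SO_{2b}$ to $\SO_{2a+2b}$.
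\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Arthur's book \cite{Ar1} describes the discrete automorphic spectrum of a quasi-split group $\SO_{2n}$ over a number field by means of $\GL_{2n}$. The standard representation does not separate a conjugacy class of $\SO_{2n}(\C)$ from its image under the outer automorphism. So the description sees each local component only up to this automorphism, independently at each place. Atobe and Gan \cite[Theorem 7.1]{AG} derived from it a multiplicity formula for $\Oo_{2n}$, in which the ambiguity is not visible. It comes back on restriction to $\SO_{2n}$. An automorphic representation of $\Oo_{2n}$ usually has infinitely many local components that break into two pieces on $\SO_{2n}$. Among the tensor products of these pieces only two should be automorphic, and neither formula says which. In particular, these formulas do not determine the Hecke eigenvalues on $\SO_{2n}$.

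Arthur's conjecture predicts that all these local choices are governed by a single global sign. The purpose of this paper is to prove this at every unramified place. We put no condition on the parameter, and the group need not be quasi-split.

What the standard representation forgets about a Satake parameter $\mathrm{diag}(x_1,\dots,x_n,x_n^{-1},\dots,x_1^{-1})$ is the sign of its Pfaffian $\prod_i(x_i-x_i^{-1})$. Let $V$ be any quadratic space of even dimension, and let $\pi$ be a discrete automorphic representation of $\SO(V)$ with parameter $\mu_1[d_1]\boxplus\dots\boxplus\mu_l[d_l]$. Our main result (Theorem \ref{main}) is the formula
\[
\Pf(\pi_v)=\pm\prod_{i=1}^l p_v(\mu_i[d_i])
\]
at all unramified places $v$, with a sign that does not depend on $v$. The factor $p_v(\mu[d])$ is explicit and depends only on $\mu$ and $d$. There are three applications.
\begin{itemize}
\item (Multiplicity formula) Arthur's formula holds for the full Hecke algebra, and not only for its symmetric part, outside the archimedean places and the places where the parameter ramifies (Theorem \ref{AMF}).
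\item (Rigidity) If two automorphic representations of $\SO(V)$ agree at almost every place up to the outer automorphism, then they are nearly equivalent up to one global outer automorphism (Corollary \ref{cor} (1)). This sharpens \cite[Proposition 7.6]{AG}.
\item (Functoriality) The weak transfers to the quasi-split group $\SO_{2n}$ from its elliptic endoscopic groups and from all its inner forms exist, with Satake parameters matching up to $\SO_{2n}(\C)$-conjugacy (Corollary \ref{cor} (2), (3)).
\end{itemize}
This is not the whole of Arthur's conjecture for $\SO_{2n}$. We do not remove the ambiguity at the finitely many ramified and archimedean places; see Remark \ref{short}.

The closest earlier results are Arthur's. He refined his classification for generic parameters of quasi-split groups in \cite[\S8.4]{Ar1}, and he took up non-generic parameters in \cite{Ar2}. His tool is the stable trace formula, and we follow him for simple parameters $\mu[d]$. This requires a local rigidity statement, whose $p$-adic proof is the argument of Ciubotaru and Okada \cite{CO} carried over to $\GL_{2n}$. For a parameter with several summands, stability may give no information at all, for instance when every local packet is a singleton. (For the analogous problem on similitude groups, see Xu \cite{X2}.) We therefore split off one summand by a construction with automorphic forms. If $d$ is maximal and $\psi'$ has degree $k$, its effect on parameters is
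\[
\psi'\boxplus\mu[d]
\ \xrightarrow{\ \text{residue}\ }\
\psi'\boxplus\mu[d+2k]
\ \xrightarrow{\ \text{Fourier coefficient}\ }\
\bigl(\psi',\ \mu[d+k]\bigr).
\]
The Fourier coefficient is attached to the partition $[(m+1)^k,1,\dots,1]$, where $m$ is the degree of $\mu$. It is a function on a product of two special orthogonal groups. We show that it is nonzero for every cuspidal $\pi$ (Proposition \ref{nonzero}), and that it multiplies Pfaffians (Corollary \ref{local}).

The construction draws on several sources. Residues of this kind were studied by M{\oe}glin \cite{M2} and Jiang--Liu--Zhang \cite{JLZ}. Ginzburg \cite{Gi} and Jiang \cite{J} use Fourier coefficients of residual representations as kernels for endoscopic lifting. Our non-vanishing proof combines root exchange \cite{GRS}, the deformation of Whittaker pairs of Gomez--Gourevitch--Sahi \cite{GGS}, and the raising of orbits of Jiang--Liu--Savin \cite{JLS}. Reading off the size of a Fourier coefficient from an exponent is modelled on Howe's theory of rank \cite{H}.

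As in \cite{AG}, we take for granted the results of \cite{Ar1}, supplemented by \cite{AGIKMS}, and the stabilization of the trace formulas on which they rest.

\subsection*{Notations}
Let $F$ be a number field, $\A$ its ring of adeles, and $\mathbf e$ a non-trivial character of $\A/F$. Put $[G]=G(F)\backslash G(\A)$. For each finite place $v$ we fix an embedding $\overline F\to\overline{F_v}$; we write $\varpi_v$ for a uniformizer and $q_v$ for the order of the residue field. The hyperbolic plane is $\Hy$, and $S_d$ is the $d$-dimensional irreducible representation of $\mathrm{SL}_2$. Normalized parabolic induction is written with $\times$ and $\rtimes$. For a quadratic space $V$, we let $\epsilon\in\Oo(V)(F)$ be an element of determinant $-1$. For two families of numbers indexed by a set of places, we write
\[
a_v\doteq b_v
\]
if $a_v=b_v$ for all $v$ in the set or $a_v=-b_v$ for all $v$ in the set.

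\section{Unramified representations of even orthogonal groups}
In this section, we define Pfaffians and recall the transfer to general linear groups.

\subsection{Pfaffians}
Let $V$ be a quadratic space over $F$ of dimension $2n$. An \emph{orientation} of $V$ is a choice of one of the two $\SO(V)(\overline F)$-orbits of maximal isotropic subspaces of $V\otimes\overline F$. The subspaces in this orbit are called positive. We fix an orientation of each space. For a finite multiset $c$ in $\C^\times$, put
\[
\Delta(c)=\prod_{x\in c}(x-x^{-1}).
\]

Let $v$ be a finite place at which $V$ splits. Take a complete isotropic flag of $V_v$ ending in a positive subspace. Let $\sigma$ be a nonzero subquotient of a principal series $\chi_1\times\dots\times\chi_n\rtimes1$ for this flag, with the $\chi_i$ unramified, and put $x_i=\chi_i(\varpi_v)$. We call the $x_i^{\pm1}$ the \emph{eigenvalues} of $\sigma$, and we set
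\[
\Pf(\sigma)=\Delta(x_1,\dots,x_n).
\]
This number is invariant under the Weyl group, hence well defined, and $\Pf(\sigma^\epsilon)=-\Pf(\sigma)$. It is zero exactly when $1$ or $-1$ is an eigenvalue. A semisimple class in $\SO_{2n}(\C)$ is determined by its eigenvalues and its Pfaffian. Changing the orientation changes the sign at all places at once. For $V=0$ we put $\Pf=1$.

We call a representation \emph{spherical} if it has a nonzero vector fixed by some hyperspecial subgroup. If $\SO(V_v)$ is unramified but not split, a Satake parameter is determined by its eigenvalues, which include $1$ and $-1$. In this case we put $\Pf=0$.

If $V=V_0\oplus\Hy^a$ over $F$, and $\rho_v$ is a subquotient of an unramified principal series of $\GL_a(F_v)$ with eigenvalues $c(\rho_v)$, then
\begin{equation}\label{ind}
\Pf(\rho_v\rtimes\sigma_v)\doteq\Delta(c(\rho_v))\,\Pf(\sigma_v).
\end{equation}

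\subsection{Transfer to general linear groups}
An \emph{isobaric sum} $\phi$ is a formal sum of cuspidal representations of general linear groups, not necessarily unitary. If all its summands are unramified at a finite place $v$, we let $c_v(\phi)$ be the multiset of Hecke eigenvalues, and we put $\Delta_v(\phi)=\Delta(c_v(\phi))$. By \cite{JS}, almost all $c_v(\phi)$ determine $\phi$. If $\mu$ is unitary and cuspidal, the elements $x$ of $c_v(\mu)$ satisfy $q_v^{-1/2}<|x|<q_v^{1/2}$ \cite{JS}. Hence
\begin{equation}\label{JS}
\Delta_v(\mu\ab^s)\neq0\qquad(s\in\R,\ |s|\geq1/2).
\end{equation}

Put $\mu[d]=\boxplus_{i=1}^d\mu\ab^{(d+1)/2-i}$. A \emph{discrete parameter} is a sum $\psi=\boxplus_i\mu_i[d_i]$ of distinct terms, in which $\mu_i$ is self-dual and cuspidal, of orthogonal type if $d_i$ is odd and of symplectic type if $d_i$ is even. It is \emph{simple} if there is one term. Let $\Sigma(\psi)$ be the set of finite places $v$ at which $\psi$ is unramified and $\pm1\notin c_v(\psi)$.

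Suppose that $V\not\cong\Hy$. Every irreducible summand of the discrete spectrum $\cA_2(\SO(V))$ has eigenvalues $c_v(\psi)$ at almost all $v$, for a unique discrete parameter $\psi$. For quasi-split groups this is in \cite{Ar1}. In general it follows from \cite[Theorem 2.1]{CZ} and from \cite[Proposition 7.5]{AG}, whose proof applies to any $V$.

An arbitrary irreducible automorphic representation $\pi$ of $\SO(V)$ is a constituent of some $\rho\rtimes\pi_0$. Here $\rho$ is induced from cuspidal representations, and $\pi_0$ is a cuspidal representation of $\SO(V_0)$ with $V_0\not\cong\Hy$. Conversely, all such constituents are automorphic \cite{L}. If $\pi_0$ has parameter $\psi$, the \emph{transfer} of $\pi$ is $\phi_\pi=\psi\boxplus\rho\boxplus\rho^\vee$.

We say that a finite place $v$ is \emph{good} for $\pi$ if $\phi_\pi$ is unramified at $v$ and $\pi_v$ is spherical with eigenvalues $c_v(\phi_\pi)$. Almost all places are good, and a good place for $\pi$ is good for $\pi_0$.

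The next lemma will let us ignore the places that are inert in a quadratic extension (compare \cite{Ra}).

\begin{lem}\label{split}
Let $\omega$ be a Hecke character with $\omega^2=1$. If $c_v(\phi)=c_v(\phi')$ for almost all $v$ with $\omega_v=1$, then $\phi\boxplus\phi\omega=\phi'\boxplus\phi'\omega$.
\end{lem}
\begin{proof}
Call the two sides $A$ and $A'$. Choose a finite place $u$ at which both are unramified, and a quadratic character $\chi$ ramified at $u$. For almost every $v$, either $c_v(A)=c_v(A')$, or both multisets are stable under multiplication by $-1$. In either case $c_v(A\boxplus A'\chi)=c_v(A'\boxplus A\chi)$. So $A\boxplus A'\chi=A'\boxplus A\chi$. Now compare the summands that are unramified at $u$.
\end{proof}

\section{Arthur's multiplicity formula for $\SO(V)$}
In this section, we recall Arthur's packets and state the main results.

\subsection{Local $A$-packets}
Suppose that $G=\SO(V)$ is quasi-split, and let $\psi$ be a discrete parameter for $G$. The local packet $\Pi^0_{\psi_v}$ is a finite multiset of $\epsilon$-orbits of representations of $G(F_v)$. Write
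\begin{equation}\label{gp}
\psi_v=\psi_0\oplus\psi_1\oplus\psi_1^\vee,
\end{equation}
where $\psi_0$ is the sum of the irreducible summands of orthogonal type. We write $\tau_{\psi_1}$ for the irreducible representation of a general linear group attached to $\psi_1$.

\begin{prop}\label{packets}
\begin{enumerate}
\item The representations $\tau_{\psi_1}\rtimes\sigma$ with $\sigma\in\Pi^0_{\psi_0}$ are irreducible, and they form $\Pi^0_{\psi_v}$.
\item If $\psi_0$ has a summand of odd dimension, every member of $\Pi^0_{\psi_v}$ is fixed by $\epsilon$.
\end{enumerate}
\end{prop}
\begin{proof}
For finite $v$, (1) is due to M{\oe}glin (\cite{M1}, \cite[Proposition 5.1]{M4}). For archimedean $v$ and bounded $\psi_v$, it is due to M{\oe}glin and Renard \cite{MR1,MR2,MR3}. An unbounded summand has a real exponent $s$ with $0<|s|<1/2$, so the entries of its infinitesimal character lie outside $\frac12\Z$. Collect all summands with entries outside $\frac12\Z$, and select those belonging to one class from each pair $\{a+\Z,-a+\Z\}$. For the parabolic subgroup so defined, no root of the unipotent radical is integral. Hence induction preserves irreducibility \cite[\S3]{GI}, and we are reduced to the bounded case. Part (2) follows from (1) and \cite[Theorem 2.2.4]{Ar1}.
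\end{proof}

Let $v$ be a finite place at which $\psi$ is unramified. If $v\in\Sigma(\psi)$, then $\psi_0=0$. So the packet is a single orbit, which consists of two spherical representations with eigenvalues $c_v(\psi)$. If $v\notin\Sigma(\psi)$, then Proposition \ref{packets} (2) applies by \eqref{JS}.

\subsection{Global $A$-packets}
Let $\cA_{2,\psi}$ be the part of $\cA_2(G)$ with parameter $\psi$. Let $\cH(G_v)$ be the local Hecke algebra, and $\cH^\epsilon(G_v)$ its $\epsilon$-invariant part. Arthur's multiplicity formula (\cite[Theorem 1.5.2]{Ar1}, \cite[Theorem 6.8]{AG}) is an isomorphism of $\bigotimes'_v\cH^\epsilon(G_v)$-modules
\begin{equation}\label{Arthur}
\cA_{2,\psi}\cong\bigoplus_{[\pi]\in\Pi^0_\psi(\varepsilon_\psi)}m_\psi\,[\pi].
\end{equation}
Here $\Pi^0_\psi(\varepsilon_\psi)$ consists of the members of $\bigotimes'_v\Pi^0_{\psi_v}$ whose character on the global component group is Arthur's character $\varepsilon_\psi$. We have $m_\psi=2$ if all $\mu_i[d_i]$ have even degree. Otherwise $m_\psi=1$, and there is no ambiguity, by Proposition \ref{packets} (2).

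\subsection{Statements}
Let $\mu$ be a cuspidal representation of orthogonal type. If its degree is even, fix a discrete representation $\pi_\mu$ of the quasi-split group with parameter $\mu$; it is cuspidal. Put
\[
p_v(\mu)=\Pf(\pi_{\mu,v})\qquad(v\in\Sigma(\mu)).
\]
Put $p_v(\mu)=0$ at the other unramified finite places, and at all of them if the degree of $\mu$ is odd. Then $p_v(\mu)^2\doteq\Delta_v(\mu)$. For
\begin{equation}\label{orth}
\phi=\mu_1\boxplus\dots\boxplus\mu_l\boxplus\rho\boxplus\rho^\vee
\qquad(\mu_i\text{ cuspidal of orthogonal type}),
\end{equation}
we define $p_v(\phi)=\Delta_v(\rho)\prod_ip_v(\mu_i)$. Since $\Delta_v(\rho^\vee)\doteq\Delta_v(\rho)$, this is independent of the presentation \eqref{orth} up to $\doteq$. We have $p_v(\phi\boxplus\phi')\doteq p_v(\phi)p_v(\phi')$ and
\[
p_v(\mu[d])\doteq
\begin{cases}
p_v(\mu)\prod_{j=1}^{(d-1)/2}\Delta_v(\mu\ab^{j})&\text{if $d$ is odd},\\[2pt]
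\prod_{j=1}^{d/2}\Delta_v(\mu\ab^{j-1/2})&\text{if $d$ is even}.
\end{cases}
\]

\begin{thm}\label{main}
Let $V$ be any quadratic space of even dimension over $F$, and let $\pi$ be any irreducible automorphic representation of $\SO(V)$. Then
\[
\Pf(\pi_v)\doteq p_v(\phi_\pi)
\]
on the set of all good places for $\pi$.
\end{thm}

Now let $G$ be quasi-split, and let $\psi$ be a discrete parameter with $m_\psi=2$. Let $S$ consist of the archimedean places and the places where $\psi$ ramifies. We define multisets $\Pi^+_\psi(\varepsilon_\psi)$ and $\Pi^-_\psi(\varepsilon_\psi)$ from $\Pi^0_\psi(\varepsilon_\psi)$ as follows. At each $v\in\Sigma(\psi)$, replace the local orbit by its element with Pfaffian $+p_v(\psi)$, respectively $-p_v(\psi)$. At the other places outside $S$ the orbits are single representations already.

\begin{thm}[Refined multiplicity formula]\label{AMF}
For every such $\psi$, we have
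\[
\cA_{2,\psi}\cong\bigoplus_{\pi\in\Pi^+_\psi(\varepsilon_\psi)}\pi\ \oplus\bigoplus_{\pi\in\Pi^-_\psi(\varepsilon_\psi)}\pi
\]
as modules over $\bigotimes_{v\in S}\cH^\epsilon(G_v)\otimes\bigotimes'_{v\notin S}\cH(G_v)$.
\end{thm}

In the following corollary, Satake parameters are taken up to conjugacy by the identity component of the $L$-group.

\begin{cor}\label{cor}
\begin{enumerate}
\item If $\pi$ and $\pi'$ are irreducible automorphic representations of $\SO(V)$ with the same transfer, then $\pi'$ is nearly equivalent to $\pi$ or to $\pi^\epsilon$.
\item Let $\pi_i$ be an irreducible automorphic representation of $\SO(V_i)$, where $\dim V_i$ is even $(i=1,2)$. Then the quasi-split inner form of $\SO(V_1\oplus V_2)$ has an automorphic representation whose Satake parameter at almost every place is the direct sum of those of $\pi_1$ and $\pi_2$.
\item Let $G$ be any inner twist of a quasi-split even special orthogonal group $G^*$. Every irreducible automorphic representation of $G$ has the same Satake parameters, at almost all places, as some automorphic representation of $G^*$.
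\end{enumerate}
\end{cor}

\begin{rem}\label{short}
At a place $v\in S$ to which Proposition \ref{packets} (2) applies, one may replace $\cH^\epsilon(G_v)$ by $\cH(G_v)$ in Theorem \ref{AMF}. We do not prove this at the other places of $S$. Our method would need there an analogue of Proposition \ref{jacquet} for all members of a local packet.
\end{rem}

\section{Simple parameters}
In this section, $\psi=\mu[d]$ is a simple discrete parameter, and the degree $m$ of $\mu$ is even. We show that all discrete representations with parameter $\psi$ have the same Pfaffians up to one sign.

\subsection{Stable characters supported on a packet}
For a semisimple endomorphism $\nu$ with real eigenvalues $\nu_i$, put $\|\nu\|^2=\sum_i\nu_i^2$.

\begin{lem}\label{norm}
Suppose that all $\nu_i$ lie in $\frac12\Z$. Let $y$ be a sum of eigenvectors of $\ad\nu$ with eigenvalues $\geq1$. Then
\[
2\|\nu\|^2\geq\sum_{j\geq1}j\rk(y^j).
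\]
Equality holds if $2\nu$ is the neutral element of an $\mathfrak{sl}_2$-triple through $y$.
\end{lem}
\begin{proof}
The map $y^j$ sends the sum of the eigenspaces of $\nu$ with eigenvalues $\geq-j/2$ into the sum of those with eigenvalues $\geq j/2$. The same holds with strict inequalities. Adding the two resulting bounds for $\dim\ker y^j$, we get
\[
2\rk(y^j)\leq2\,\#\{i:|\nu_i|>j/2\}+\#\{i:|\nu_i|=j/2\}.
\]
Multiply by $j$ and sum over $j$. An eigenvalue $\pm a/2$ contributes $a(a-1)+a=a^2$, which gives the inequality. In the last case, a Jordan block of size $b$ contributes $(b^3-b)/6$ to each side.
\end{proof}

Let $G$ be quasi-split, and let $v$ be any place. We consider virtual characters of $G(F_v)$ modulo $\epsilon$, or equivalently $\epsilon$-invariant ones. As $\psi$ is simple, the element $-1$ of Arthur's $\mathrm{SL}_2$ has central image. So the stable character attached to $\psi_v$ is
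\[
\Theta_{\psi_v}=\sum_{\sigma\in\Pi^0_{\psi_v}}\sigma,
\]
without signs.

\begin{prop}\label{rigid}
Some orbit occurs exactly once in $\Pi^0_{\psi_v}$. Every stable linear combination $\Xi$ of members of $\Pi^0_{\psi_v}$ is a multiple of $\Theta_{\psi_v}$.
\end{prop}

\begin{proof}
In \eqref{gp} we have $\psi_0=\phi_0\boxtimes S_d$ with $\dim\phi_0$ even. If $v$ is complex, then $\phi_0$ is trivial and $\psi_0$ has trivial component group. The packet is then a singleton, by \cite{MR1} and Proposition \ref{packets}. So we suppose that $v$ is real or finite.

Write $I(\phi,\eta)$ for the standard module attached to an $L$-parameter $\phi$ and a character $\eta$ of its component group. The sums $\Theta_\phi=\sum_\eta I(\phi,\eta)$ form a basis of the stable virtual characters (\cite[Chapter 18]{ABV}; \cite[Theorem 2.2.1]{Ar1} and \cite{Ar3}). The members of a packet, and the standard modules in their expansions, have the infinitesimal character of its parameter. For finite $v$ this means the extended cuspidal support of \cite[\S4]{M3}.

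\emph{Reduction to $\psi_0$.} By Proposition \ref{packets}, $\Xi=\tau_{\psi_1}\rtimes\Xi_0$ with $\Xi_0$ supported on $\Pi^0_{\psi_0}$. Expand $\tau_{\psi_1}$ in standard modules $I(\phi_1)$, and $\Xi_0$ in standard modules $I(\phi,\eta)$. In view of its infinitesimal character, $\phi_1$ has no irreducible orthogonal summand. Hence
\[
I(\phi_1)\rtimes I(\phi,\eta)=I(\phi\oplus\phi_1\oplus\phi_1^\vee,\eta)
\]
with the same component group, and $\phi$ can be recovered from the sum. It follows that $\Xi_0\mapsto\tau_{\psi_1}\rtimes\Xi_0$ is injective, and that $\Xi_0$ is stable if $\Xi$ is. So we may assume that $\psi_v=\psi_0$. We still write $m=\dim\phi_0$.

\emph{Exponents.} For an $L$-parameter, or an irreducible representation, let $\nu$ be the real exponent of the Weil group in the standard representation. A constituent of a standard module other than the Langlands quotient has strictly smaller $\|\nu\|$ \cite[IV.4.13, XI.2.13]{BW}. For stable $\Xi\neq0$, the following three numbers are therefore equal:
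\begin{itemize}
\item the maximum of $\|\nu\|$ over the irreducible terms of $\Xi$;
\item its maximum over the $\Theta_\phi$ occurring in $\Xi$;
\item its maximum over the irreducible terms of the transfer of $\Xi$ to twisted $\GL_{md}$.
\end{itemize}
Call this number $|\Xi|$. The transfer of $\Theta_{\psi_v}$ is the twisted character of $\tau_{\psi_v}$. Thus, if $\phi_{\psi_v}$ is the $L$-parameter attached to $\psi_v$, all terms of $\Theta_{\psi_v}-\Theta_{\phi_{\psi_v}}$ have $\|\nu\|<|\Theta_{\psi_v}|$. So the members of the $L$-packet of $\phi_{\psi_v}$ occur exactly once, and all other members have smaller $\|\nu\|$. This proves the first assertion. After subtracting a multiple of $\Theta_{\psi_v}$, it remains to derive a contradiction from
\begin{equation}\label{smaller}
\Xi\neq0,\qquad|\Xi|<|\Theta_{\psi_v}|.
\end{equation}

\emph{The $p$-adic case} (cf.\ \cite{CO}). Aubert duality, written with a hat, preserves stability. Up to sign it commutes with the transfer, and it sends the twisted character of an irreducible $\tau$ to that of $\hat\tau$; see \cite[Appendix A]{X1} and \cite{AGIKMS}. Every irreducible term of $\hat\Xi$ occurs in $\hat\Theta_{\psi_v}$, so $|\hat\Xi|\leq\|\nu(\hat\tau_{\psi_v})\|$. Let $\lambda$ be the real exponent of the infinitesimal character, and let $\tau$ occur in the transfer of $\Xi$. Then
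\begin{equation}\label{sum}
\|\nu(\tau)\|^2+\|\nu(\hat\tau)\|^2<\|\nu(\tau_{\psi_v})\|^2+\|\nu(\hat\tau_{\psi_v})\|^2=\|\lambda\|^2.
\end{equation}
By \cite{MW1}, the multisegments of $\tau$ and $\hat\tau$ are represented by commuting nilpotent operators $x$ and $y$ with $[\lambda,x]=x$ and $[\lambda,y]=-y$. Choose neutral elements $h_x$ and $h_y$ commuting with $\lambda$. Then $\nu(\tau)=\lambda-h_x/2$ and $\|\nu(\hat\tau)\|^2=\|\lambda\|^2-\|h_y/2\|^2$. As $y$ commutes with $x$, its $h_x$-weights are $\geq0$. So its $\nu(\tau)$-weights are $\leq-1$. Lemma \ref{norm} gives $\|\nu(\tau)\|\geq\|h_y/2\|$, which contradicts \eqref{sum}.

\emph{The real case.} We drop the $\epsilon$-invariance, and assume that $\Xi$ has a single infinitesimal character $\lambda$. Its entries are integers. Let $\hat G=\SO_{md}(\C)$, with Weyl group $W$ and flag variety $\mathcal B$. By \cite{ABV}, the $L$-parameters with infinitesimal character $\lambda$ correspond to the orbits $C$ of the groups $K=Z_{\hat G}(\iota)$ on $\hat G/P(\lambda)$. Here $\iota$ runs over the $\hat G$-classes in $\Oo_{md}(\C)$ with $\iota^2=1$ and prescribed determinant. Write $\Xi=\sum_Ca_C\Theta_C$. Let $\tilde C$ be the open $K$-orbit in the preimage of $C$ in $\mathcal B$.

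Fix a regular infinitesimal character with integer entries, and let $T$ be the translation functor from it to $\lambda$. At the regular infinitesimal character, $W$ acts on virtual characters by coherent continuation. Let $\cL$ be the span of the conormal cycles $[T^*_{C'}]$ of the $K$-orbits $C'$ in $\mathcal B$, for all $\iota$. We use the following known facts. The Springer representation $E(\mathcal O)$ is normalized by $E(0)=\sgn$.
\begin{enumerate}
\item[(a)] There is a pairing between the stable characters at the regular infinitesimal character and the $W$-module $\cL$, which is $W$-invariant up to $\sgn$. The value $\langle\Theta_{C''},[T^*_{C'}]\rangle$ is zero unless $C''\subset\overline{C'}$, and is $\pm1$ if $C''=C'$. Moreover $T\Theta_{\tilde C}=\Theta_C$. See \cite[Theorem 1.31, Chapters 16--19]{ABV}, \cite{V} and \cite{T}.
\item[(b)] The cycles whose moment image lies in a given closed union of nilpotent orbits span a $W$-submodule of $\cL$. Its composition factors occur in the spaces $H_{\mathrm{top}}(\mathcal B_y)^{Z_K(y)}$, with $y$ in this union and $\iota y\iota^{-1}=-y$. The stabilizer $W_\lambda$ acts on $[T^*_{\tilde C}]$ by $\sgn$. See \cite{T,Ro}.
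\item[(c)] Suppose that the annihilator of an irreducible representation has associated variety $\overline{\mathcal O}$. Then each constituent of the $W$-module it generates lies in a family whose special orbit is contained in $\overline{\mathcal O}$ \cite{BV1,V}. The representation $E(\hat{\mathcal O})\otimes\sgn$ lies in the family of the orbit dual to $\hat{\mathcal O}$, whose partition is the D-collapse of the transpose \cite{BV2}.
\item[(d)] The associated variety of the annihilator of a member of $\Pi^0_{\psi_v}$ lies in the closure of an orbit dual to $[d^m]$ \cite{AAM,AIMV}. In particular its Jordan blocks have size at most $m$.
\end{enumerate}

Let $\cL_0\subset\cL$ be the submodule in (b) for the nilpotent elements with more than $m$ Jordan blocks. An element $y$ as in (b) decomposes into $\iota$-stable Jordan blocks, and those of odd size may be taken non-degenerate. Changing the sign on such blocks shows that $Z_K(y)$ meets every component of $Z_{\hat G}(y)$. So the composition factors of $\cL_0$ are of the form $E(\hat{\mathcal O})$. The number of parts of $\hat{\mathcal O}$ is even, hence at least $m+2$. Its dual therefore has a part of size at least $m+1$.

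Put $\Xi'=\sum_Ca_C\Theta_{\tilde C}$. Let $\Xi''$ be obtained from $\Xi$ by replacing each irreducible term by the irreducible representation that translates to it. This does not change associated varieties. Let $e_\lambda$ be the averaging operator of $W_\lambda$. The kernel of $T$ is spanned by irreducible representations on which some reflection in $W_\lambda$ acts by $-1$. So $e_\lambda\Xi'=e_\lambda\Xi''$. By (a), (c) and (d), this stable character is orthogonal to $\cL_0$.

Choose $C$ minimal with $a_C\neq0$. By (a) and (b),
\[
\langle e_\lambda\Xi',[T^*_{\tilde C}]\rangle=\langle\Xi',[T^*_{\tilde C}]\rangle=\pm a_C\neq0.
\]
So the moment image of $T^*_{\tilde C}$ contains an element $y$ with at most $m$ Jordan blocks. Represent $C$ by a $\lambda$ that commutes with $\iota\lambda\iota^{-1}$. The exponent of the corresponding $L$-parameter is $\nu=(\lambda+\iota\lambda\iota^{-1})/2$. After conjugation by $K$, the element $y$ lies in the nilradical of $P(\lambda)$, and $\iota y\iota^{-1}=-y$. So the weights of $y$ for $\lambda$, for $\iota\lambda\iota^{-1}$, and hence for $\nu$, are $\geq1$. Since $\rk(y^j)\geq m(d-j)$, Lemma \ref{norm} gives
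\[
2|\Xi|^2\geq2\|\nu\|^2\geq\sum_{j=1}^{d}jm(d-j)=2|\Theta_{\psi_v}|^2.
\]
This contradicts \eqref{smaller}.
\end{proof}

\subsection{The stable trace formula}
The next proof follows Arthur's treatment of generic parameters in \cite[\S8.4]{Ar1}.

\begin{prop}\label{simple}
Let $\pi$ and $\pi^\circ$ be discrete representations with parameter $\psi=\mu[d]$ of $G=\SO(V)$ and of its quasi-split inner form $G^*$. Let $\Sigma'$ be the set of $v\in\Sigma(\psi)$ at which $V$ splits. Then every $v\in\Sigma'$ is good for $\pi$, and $\Pf(\pi_v)\doteq\Pf(\pi^\circ_v)$ on $\Sigma'$.
\end{prop}
\begin{proof}
We may assume that $\Sigma'\neq\emptyset$. Consider the part of the stabilized discrete trace formula whose Hecke eigenvalues transfer to $\psi$ \cite[Lemma 3.3.1]{Ar1}. The eigenvalues of a term coming from a proper Levi subgroup, or from a proper elliptic endoscopic group, transfer to a sum of at least two unitary discrete representations of general linear groups. For endoscopic groups this follows from the inductive definition of the stable distributions. As $\mu[d]$ is not such a sum, these terms vanish. So the trace on $\cA_{2,\psi}(G^*)$ is stable, and it transfers to the trace on $\cA_{2,\psi}(G)$.

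At $v\in\Sigma'$, identify $G_v$ with $G_v^*$ compatibly with the orientations; the transfer of functions is then the identity. By linear independence of characters, some summand of $\cA_{2,\psi}(G^*)$ agrees with $\pi$ at all $v\in\Sigma'$. So we may assume that $G=G^*$. The first assertion now follows from Proposition \ref{packets}.

Let $u\notin\Sigma(\psi)$, and write $\mathrm{mult}$ for the multiplicity in $\cA_{2,\psi}$. By linear independence again, $\sum_\sigma\mathrm{mult}(\sigma\otimes\pi^u)\,\sigma$ is a stable character of $G(F_u)$. It is nonzero with non-negative coefficients, so by Proposition \ref{rigid} it meets every orbit in $\Pi^0_{\psi_u}$. We can thus move $\pi_u$ into any prescribed orbit of the packet, keeping $\pi^u$ fixed and $\pi$ automorphic.

The orbits of $\pi_u$ and $\pi^\circ_u$ are equal and occur once in the packet for almost all $u$, and for all $u\in\Sigma(\psi)$. By changing finitely many components outside $\Sigma(\psi)$, we can arrange this for all $u$. By \eqref{Arthur}, the representations with these local orbits have total multiplicity two. Since $\pi^\circ$ and $(\pi^\circ)^\epsilon$ are distinct and both occur, $\pi$ is one of them.
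\end{proof}

\section{Residual representations and their Fourier coefficients}
In this section, $\pi$ is a cuspidal representation of $\SO(V)$ with parameter
\[
\psi=\boxplus_a\mu_a[d_a]=\psi'\boxplus\mu[d],\qquad d=\max_ad_a.
\]
We assume that the degree $m$ of $\mu$ is even, and we let $k$ be the degree of $\psi'$. We also allow the case where $V=0$, $d=0$ and $\mu$ is of symplectic type. Put
\[
V_j=V\oplus\Hy^{jm},\qquad s_j=\frac{d-1}{2}+j.
\]

\subsection{Residues}
\begin{prop}\label{residue}
Let $l\geq1$, and let $P$ be the standard parabolic subgroup of $\SO(V_l)$ with Levi factor $\GL_m^l\times\SO(V)$. There is an irreducible $\cE\subset\cA_2(\SO(V_l))$ with the following properties.
\begin{enumerate}
\item Its parameter is $\psi'\boxplus\mu[d+2l]$. Every good place for $\pi$ at which $\mu$ is unramified is good for $\cE$, and at these places
\[
\Pf(\cE_v)\doteq\Pf(\pi_v)\prod_{j=1}^l\Delta_v(\mu\ab^{s_j}).
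\]
\item Its only nonzero cuspidal component is its constant term along $P$, which lies in $\mu\ab^{-s_l}\times\dots\times\mu\ab^{-s_1}\rtimes\pi$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the Eisenstein series $\mathrm{Eis}(z,\varphi)$ induced from $\mu\ab^{z_l}\times\dots\times\mu\ab^{z_1}\rtimes\pi$, near the point $s=(s_l,\dots,s_1)$ of the open positive chamber. Its singularities are those of its constant term $\sum_wM(w,z)\varphi$. Each $M(w,z)$ is a product of rank one operators, one for each reduced root that $w$ makes negative. In the positive chamber these operators have at most simple poles \cite[IV.1]{MW3}.

The operator for a root $z_j\pm z_i$ has a pole there only at $z_j\pm z_i=1$ \cite{MW2}. Suppose that the operator for the root $z_j$ had a pole at $s_j$ with $j\geq2$. Its residue would give a discrete representation of $\SO(V_1)$ with transfer $\psi\boxplus\mu\ab^{s_j}\boxplus\mu\ab^{-s_j}$. This is not a discrete parameter, since $\mu\ab^{s_j-1}$ does not occur in it. Hence $\ell(z)\mathrm{Eis}(z,\varphi)$ is holomorphic at $s$, where
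\[
\ell(z)=(z_1-s_1)\prod_{j=1}^{l-1}(z_{j+1}-z_j-1).
\]
Moreover $\ell(z)M(w,z)$ vanishes at $s$ unless $w$ makes all simple roots negative, that is, unless $w$ is the longest element $w_0$. So the value of $\ell(z)\mathrm{Eis}(z,\varphi)$ at $s$ has constant term $\ell(z)M(w_0,z)\varphi|_{z=s}$, with exponent $-s$. It is square-integrable by Langlands' criterion.

Let $S'$ be the finite complement of the set of places in (1), and take $\varphi$ spherical outside $S'$. The places outside $S'$ contribute to $M(w_0,z)\varphi$ the factor
\[
\prod_{i<j,\ \pm}\frac{L^{S'}(z_j\pm z_i,\mu\times\mu)}{L^{S'}(1+z_j\pm z_i,\mu\times\mu)}
\ \prod_j\frac{L^{S'}(2z_j,\mu,\wedge^2)}{L^{S'}(1+2z_j,\mu,\wedge^2)}
\ \prod_{j,a}\frac{L^{S'}(z_j-\frac{d_a-1}{2},\mu\times\mu_a)}{L^{S'}(z_j+\frac{d_a+1}{2},\mu\times\mu_a)}.
\]
Since $d$ is maximal, at $z=s$ all arguments are $\geq1$, and those in the denominators are $>1$. By \cite{JS,Sh}, the product of this factor with $\ell(z)$ is holomorphic and nonzero at $s$. Here the pole along $z_1=s_1$ comes from the summand $\mu[d]$ of $\psi$, or from $\wedge^2$ if $d=0$.

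It follows that the product of the unnormalized local operators at $S'$ is holomorphic at $s$. It is nonzero there, as one sees on sections supported in the open Bruhat cell. So some residue is nonzero and spherical outside $S'$. Let $\cE$ be an irreducible summand of the representation it generates.
\end{proof}

\begin{cor}\label{simple2}
In Proposition \ref{simple}, we have $\Pf(\pi_v)\doteq p_v(\mu[d])$ on $\Sigma'$.
\end{cor}
\begin{proof}
If $d=1$, take $\pi^\circ=\pi_\mu$. Otherwise let $\pi^\circ$ be the residual representation obtained from $\pi_\mu$ if $d$ is odd, and from $V=0$ if $d$ is even.
\end{proof}

\subsection{Root exchange}
Let $G$ be a special orthogonal group over $F$ with Lie algebra $\g$ and trace form $\kappa$. Let $\fu\subset\g$ be a subalgebra of nilpotent elements, and let $f\in\g$ satisfy $\kappa(f,[\fu,\fu])=0$. For a smooth function $\varphi$ on $[G]$, put
\[
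\cF(\fu,f)\varphi(g)=\int_{[\exp\fu]}\varphi(ug)\,\mathbf e(-\kappa(f,\log u))\,du.
\]
Suppose that $(e,h,f)$ is an $\mathfrak{sl}_2$-triple and that $\ad h$ has even eigenvalues. Its \emph{Fourier coefficient} is $\cF(\fn,f)$, where $\fn$ is the sum of the positive eigenspaces. The \emph{type} of the coefficient is the partition of $f$.

We recall the deformation of \cite{GGS}. Let $(e,h,f)$ be any $\mathfrak{sl}_2$-triple, and let $Z\in\g$ be a semisimple element with integer eigenvalues that commutes with it. Let $\g(a,b)$ be the joint eigenspace of $\ad h$ and $\ad Z$, and assume that $\g(1,0)=0$. Call $t\geq0$ \emph{critical} if $a+tb=1$ for some $(a,b)$ with $\g(a,b)\neq0$. For non-critical $t$, put
\[
\fu_t=\bigoplus_{a+tb>1}\g(a,b).
\]
We write $\fu_{t-}$ and $\fu_{t+}$ for this algebra just before and just after $t$, and $\fu_\infty$ for its value at large $t$.

For critical $t>0$ we have $\fu_{t\pm}=\fv\oplus\fw^\pm$, where
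\[
\fv=\bigoplus_{a+tb>1}\g(a,b),\qquad\fw^\pm=\bigoplus_{a+tb=1,\ \pm b>0}\g(a,b).
\]
Put $\fz_t=\fw^+\cap\g^f$, where $\g^f$ is the centralizer of $f$. The form $\kappa(f,[\cdot,\cdot])$ pairs $\g(a,b)$ with $\g(2-a,-b)$, and its radical $\g^f$ lies in degrees $a\leq0$. So it puts $\fw^+/\fz_t$ and $\fw^-$ in perfect duality.

\begin{lem}\label{exchange}
Let $t>0$ be critical. Suppose that $f'=f$, or that $t<1$ and $f'\in f+\g(0,-2)$. Then
\[
\cF(\fu_{t+},f')\varphi(g)=\int_{(\fw^+/\fz_t)(\A)}\cF(\fu_{t-}\oplus\fz_t,f')\varphi(\exp(y)g)\,\mathbf e(-\kappa(f',y))\,dy.
\]
On a right-invariant space of functions, $\cF(\fu_{t+},f')$ vanishes if and only if $\cF(\fu_{t-}\oplus\fz_t,f')$ does.
\end{lem}
\begin{proof}
The commutators of $\fv\oplus\fw^+\oplus\fw^-$ lie in degrees $a+tb\geq2$, where $\kappa(f',\cdot)=\kappa(f,\cdot)$. So both algebras are maximal isotropic for $\kappa(f',[\cdot,\cdot])$, and both contain the commutators. The assertion is now the root exchange lemma (\cite[Lemma 7.1, Corollary 7.1]{GRS}, \cite[\S6]{GGS}).
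\end{proof}

\subsection{Non-vanishing}
\begin{prop}\label{nonzero}
Suppose that $k>0$, and take $l=k$ in Proposition \ref{residue}. Then $\cE$ has a nonzero Fourier coefficient of type $[(m+1)^k,1,\dots,1]$.
\end{prop}
\begin{proof}
We work with smooth vectors. For a function $\varphi$ on $[\SO(V_{j+1})]$, take its constant term along the parabolic subgroup with Levi factor $\GL_m\times\SO(V_j)$, and then the Whittaker integral on $\GL_m$. Call the result $\mathcal W\varphi$. Put $\cE_k=\cE$, and let $\cE_j$ be the space of restrictions to $\SO(V_j)(\A)$ of the functions in $\mathcal W\cE_{j+1}$.

For $\tau\in\R_{>0}\subset\A^\times$, let $Z(\tau)$ be the scalar $\tau$ in $\GL_m$, and let $|\tau|$ be the idele norm. An automorphic form is determined by its cuspidal components, and $\mu$ is generic. So Proposition \ref{residue} (2) shows that all $\cE_j$ are nonzero and that
\begin{equation}\label{exponent}
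\mathcal W\varphi(Z(\tau)g)=\delta(Z(\tau))^{1/2}\,|\tau|^{-ms_{j+1}}\,\mathcal W\varphi(g)\qquad(\varphi\in\cE_{j+1}),
\end{equation}
where $\delta$ is the modulus character of the parabolic subgroup.

We prove by induction on $j\leq k$ that $\cE_j$ has a nonzero coefficient of type $[(m+1)^j,1,\dots,1]$. For $j=0$ there is nothing to prove. Suppose that it holds for some $j<k$.

Write $V_{j+1}=V_j\oplus(S_m\otimes E)$, where $E$ is a symplectic plane. Let $(e,h,f)$ be the sum of the given triple on $V_j$ and the standard triple on $S_m$. Let $(e_E,Z,f_E)$ be the standard triple of $\mathfrak{sp}(E)$. We arrange that $Z$ generates the group $Z(\tau)$, and that $f$ defines the Whittaker character. If $\g(a,b)\neq0$, then $a\equiv b\bmod2$ and $|b|\leq2$. So the only critical value in $(0,1]$ is $1/2$, and
\[
\fu_{0+}=\g(1,1)\oplus\bigoplus_{a\geq2}\g(a,b),\qquad\fz_{1/2}=Fe_E.
\]
The coefficient $\cF(\fu_\infty,f)$ is $\mathcal W$ followed by the given coefficient of $\cE_j$. Hence it is nonzero on $\cE_{j+1}$. We claim that
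\begin{equation}\label{claim}
\cF(\fu_{0+}\oplus Fe_E,\ f+cf_E)\neq0\ \text{ on }\cE_{j+1}\ \text{ for some }c\in F^\times.
\end{equation}
In Steps 1--3 we assume that this is false. Then $\Phi=\cF(\fu_{0+},f)\varphi$ is left invariant under $\exp(\A e_E)$ for every $\varphi\in\cE_{j+1}$. For a $Z$-stable subquotient $\mathfrak a$ of $\g$, put $\mathrm t(\mathfrak a)=\tr(\ad Z\mid\mathfrak a)$.

\emph{Step 1.} Put $q=\dim\g(1,1)$. We have $q=\mathrm t(\fu_{0+})$, because each eigenspace of $\ad h$ is an $\Sp(E)$-module. We show that
\begin{equation}\label{weil}
\Phi(Z(\tau)g)=|\tau|^{q/2}\Phi(g).
\end{equation}
The group $N_1=\exp(\bigoplus_{a\geq1}\g(a,b))$ maps onto the Heisenberg group of $\g(1,1)\oplus\g(1,-1)$. Let $\Omega$ be the Weil representation of $N_1(\A)\rtimes\mathrm{Mp}(E)(\A)$ on the Schwartz functions $\xi$ on $\g(1,-1)(\A)$, and let $\vartheta_\xi$ be the theta series. Unfolding gives
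\[
\mathrm{FJ}(\gamma):=\int_{[N_1]}\varphi(n\gamma)\overline{\vartheta_\xi(n\gamma)}\,dn
=\int_{\exp\fu_{0+}(\A)\backslash N_1(\A)}\Phi(n\gamma)\,\overline{(\Omega(n\gamma)\xi)(0)}\,dn.
\]
By the first expression, $\mathrm{FJ}$ is left invariant under $\Sp(E)(F)$. By the second, it is left invariant under $\exp(\A e_E)$. The group that these generate contains the identity component of $\mathrm{Mp}(E)(F_\infty)$. So $\mathrm{FJ}(Z(\tau))=\mathrm{FJ}(1)$.

Now $(\Omega(Z(\tau))\xi)(0)=|\tau|^{q/2}\xi(0)$, and conjugation by $Z(\tau)$ has modulus $|\tau|^{-q}$ on $\g(1,-1)(\A)$. Hence
\[
\int_{\g(1,-1)(\A)}\Bigl(|\tau|^{-q/2}\Phi(Z(\tau)\exp y)-\Phi(\exp y)\Bigr)\overline{\xi(y)}\,dy=0
\]
for all $\xi$. This proves \eqref{weil} for $g=1$, and hence for all $g$ by translating $\varphi$.

\emph{Step 2.} Let $t>0$ be critical. Suppose that all the functions $\cF(\fu_{t-},f)\varphi$ transform on the left under $Z(\tau)$ by $|\tau|^{x}$. The $y\in\fz_t(\A)$ for which $\exp y$ fixes them on the left form a closed subgroup. It contains $\fz_t(F)$ and is stable under $Z(\tau)$, whose weights on $\fz_t$ are positive. So it contains $\fz_t(F_\infty)$, and it equals $\fz_t(\A)$ by strong approximation. Thus $\cF(\fu_{t-}\oplus\fz_t,f)=\cF(\fu_{t-},f)$.

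By Lemma \ref{exchange}, the functions $\cF(\fu_{t+},f)\varphi$ transform by $|\tau|^{x'}$ with $x'=x+\mathrm t(\fw^+/\fz_t)$. Since $\mathrm t(\fw^-)=-\mathrm t(\fw^+/\fz_t)$, this says
\[
2x'-\mathrm t(\fu_{t+})=2x-\mathrm t(\fu_{t-})-\mathrm t(\fz_t).
\]
The sum of all $\fz_t$ is the part $\g^f_{>0}$ of $\g^f$ on which $Z$ has positive weights. Starting from \eqref{weil}, we find that $\cF(\fu_\infty,f)\varphi$ transforms by $|\tau|^{x}$ with $2x-\mathrm t(\fu_\infty)=-\mathrm t(\g^f_{>0})$. This coefficient is nonzero, and $\delta(Z(\tau))=|\tau|^{\mathrm t(\fu_\infty)}$. So \eqref{exponent} yields
\begin{equation}\label{balance}
2ms_{j+1}=\mathrm t(\g^f_{>0}).
\end{equation}

\emph{Step 3.} The $Z$-weight $1$ part of $\g$ is $S_m\otimes V_j$. The kernel of $f$ on $S_m\otimes S_p$ has dimension $\min(m,p)$, so its kernel on $S_m\otimes V_j$ has dimension $\dim V_j-j$. The $Z$-weight $2$ part is $\wedge^2S_m$, on which the kernel has dimension $m/2$. Since $\dim V_j=md+k+2jm$, we get
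\[
\mathrm t(\g^f_{>0})=md+2jm+m+k-j=2ms_{j+1}+k-j.
\]
This contradicts \eqref{balance}, because $j<k$. So \eqref{claim} holds.

\emph{Step 4.} By \eqref{claim} and Lemma \ref{exchange} at $t=1/2$, we have $\cF(\fu_1,f+cf_E)\neq0$ on $\cE_{j+1}$. This is the Fourier coefficient of the triple $(e+c^{-1}e_E,\ h+Z,\ f+cf_E)$. As $S_m\otimes S_2=S_{m+1}\oplus S_{m-1}$, its type is $[(m+1)^{j+1},m-1,1,\dots,1]$.

Write this triple as the sum of a triple $(e_1,h_1,f_1)$ supported on the blocks of size $m+1$ and a triple $(e_2,h_2,f_2)$ supported on their orthogonal complement. Apply the deformation to $(e_1,h_1,f_1)$, with $h_2$ in place of $Z$ and with $f'=f_1+f_2$. Now all $a$ and $b$ are even, so $0$ and $1$ are not critical. We know that $\cF(\fu_1,f')\neq0$. By Lemma \ref{exchange}, $\cF(\fu_{t+},f')\neq0$ implies $\cF(\fu_{t-},f')\neq0$ for each critical $t<1$. Hence $\cF(\fu_0,f')=\cF(\fu_0,f_1)$ is nonzero. It has type $[(m+1)^{j+1},1,\dots,1]$, which completes the induction.
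\end{proof}

\section{Twisted Jacquet modules}
In this section, we compute the local counterpart of the coefficient in Proposition \ref{nonzero}. Put $m=2r$, $D=d+2k$ and $\V=V_k$. Let $(e,h,f)$ be a triple whose coefficient is nonzero on $\cE$. Then
\[
\V=(U\otimes S_{m+1})\oplus V'=\bigoplus_{i=-r}^rU_i\oplus V',\qquad\dim U=k,\quad\dim V'=m(D-k).
\]
Here $h$ acts on $U_i$ by $2i$, and we identify $U$ with $U_0$. We say that $U_i$ has degree $i$ and that $V'$ has degree $0$. For $1\leq j\leq r$, put
\[
X_j=U_r\oplus\dots\oplus U_{r-j+1},\qquad X_j^*=U_{-r}\oplus\dots\oplus U_{-r+j-1}.
\]
We orient $\V$ so that the sum of $X_r^*$ and positive subspaces of $U$ and $V'$ is positive.

Let $\mathfrak p\subset\mathfrak{so}(\V)$ be the stabilizer of the flag $X_\bullet$. Let $\fn$ be its nilradical, and let $N=\exp\fn$, with the character $\mathbf e_f(\exp y)=\mathbf e(\kappa(f,y))$. The groups
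\[
H=\SO(U)\times\SO(V')\ \subset\ H^+=\mathrm S(\Oo(U)\times\Oo(V'))
\]
normalize $N$ and fix $\mathbf e_f$. At a finite place $v$, let $J$ be the exact functor of $(N(F_v),\mathbf e_f)$-coinvariants.

\subsection{Degenerate principal series}
We work over $F_v$. Let $Q$ be the stabilizer of an isotropic flag $L_1\subset\dots\subset L_r$ in $\V$ with $\dim L_j=jD$. Let $\sigma$ be an irreducible representation of $\SO(L_r^\perp/L_r)$, and let $\chi_1,\dots,\chi_r$ be characters. Consider the representation
\[
I=\chi_1({\det}_D)\times\dots\times\chi_r({\det}_D)\rtimes\sigma
\]
induced from $Q$. We call a flag \emph{standard} if $L_j=X_j^*\oplus L_j'$ for an isotropic flag $L'_\bullet$ in $V'$. Then $L_r'$ is a Lagrangian of $V'$, and $L_r^\perp/L_r=U$.

\begin{prop}\label{jacquet}
If $V'$ is not split, then $J(I)=0$. If it is split, conjugate $Q$ in $\SO(\V)$ so that its flag is standard with $L_r'$ positive. Then
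\[
J(I)\cong(\sigma\boxtimes I')\oplus(\sigma^\epsilon\boxtimes I'^\epsilon),\qquad
I'=\chi_1({\det}_{D-k})\times\dots\times\chi_r({\det}_{D-k})\rtimes1,
\]
as representations of $H$. Here $I'$ is induced from the stabilizer $Q'$ of $L'_\bullet$.
\end{prop}
\begin{proof}
View $I$ as the space of sections of an equivariant sheaf on the variety of flags. For a flag $L_\bullet$, let $\fq$ be its stabilizer, and let $\fq^0$ be the kernel of $\fq\to\mathfrak{so}(L_r^\perp/L_r)$. The group $\exp(\fn\cap\fq^0)$ acts trivially on the stalk at $L_\bullet$. Call the flag \emph{relevant} if $\mathbf e_f$ is trivial on this group.

We have $\fn^\perp=\mathfrak p$ and $(\fq^0)^\perp=\{x:xL_j\subset L_{j-1}\text{ for all }j\}$, where $L_0=0$. So $L_\bullet$ is relevant if and only if there is
\[
x\in f+\mathfrak p\quad\text{with}\quad xL_j\subset L_{j-1}\quad(1\leq j\leq r).
\]
A standard flag is relevant, with $x=f$. We show that every relevant flag is $N$-conjugate to a standard one. The \emph{leading term} of a vector is its nonzero component of lowest degree. If $w$ has leading term $w_0$ and $f^jw_0\neq0$, then $x^jw$ has leading term $f^jw_0$.

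Since $x^rL_r=0$, we have $x^r\V\subset L_r^\perp$. For $u,u'\in U_r$ we have $\langle x^ru,x^ru'\rangle=\langle f^ru,f^ru'\rangle$, which is a non-degenerate form on $U_r$. As $\dim L_r^\perp/L_r=k$, it follows that $L_r^\perp=x^rU_r\oplus L_r$. So for $0\neq u\in U_r$ we can write
\[
x^{r+1}u=x^ru'+w\qquad(u'\in U_r,\ w\in L_r).
\]
The leading term of $w$ is $f^{r+1}u$. Hence $x^iw\in L_{r-i}$ has leading term $f^{r+1+i}u\in U_{-1-i}$ for $0\leq i<r$. This proves that $L_j+X_j^\perp=\V$ for all $j$.

We can therefore choose nested complements of the $X_j^\perp$ inside the $L_j$. They form an isotropic flag opposite to $X_\bullet$, and $N$ is transitive on such flags. So we may assume that $L_j\supset X_j^*$ for all $j$. Then $L_j=X_j^*\oplus(L_j\cap X_j^\perp)$.

A nonzero $w\in L_j\cap X_j^\perp$ satisfies $x^jw=0$, and its leading term has degree $\geq j-r$. As $f^j$ is injective on $U_i$ for $i\geq j-r$, this leading term lies in $V'$. So $w\in V'\oplus X_r$. Since $w$ is orthogonal to $X_r^*\subset L_r$, we get $w\in V'$. Thus the flag is standard.

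So the relevant flags form one $H^+N$-orbit if $V'$ is split, and there are none otherwise. An orbit is locally closed. By \cite[Theorems 6.9 and 6.15]{BZ}, only this orbit contributes to $J(I)$.

The stabilizer of our standard flag in $H^+N$ is $(\SO(U)\times Q')\ltimes(N\cap Q)$. Since $h\in\fq$ acts by zero on $L_r^\perp/L_r$, we have $\fn\cap\fq\subset\fq^0$. So $N\cap Q$ acts trivially on the stalk, and $\mathbf e_f$ is trivial on $N\cap Q$. Integration over $(N\cap Q)\backslash N$ now identifies $J(I)$ with the representation of $H^+$ induced from
\[
\sigma\otimes\chi_1(\det)\otimes\dots\otimes\chi_r(\det)\otimes
\delta_Q^{1/2}\,\delta_{Q'}^{-1/2}\,\bigl|\det(\mathrm{Ad}\mid\fn/\fn\cap\fq)\bigr|.
\]
It remains to see that the last character is trivial. Let $a\in\GL(L'_j/L'_{j-1})$. The exponents of $|\det a|$ in $\delta_Q$ and $\delta_{Q'}$ are
\[
(2r-2j+1)D+k-1\qquad\text{and}\qquad(2r-2j+1)(D-k)-1.
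\]
Half their difference is $(r-j+1)k$. The space $\fn/\fn\cap\fq$ contains $(j-1)k$ copies of the standard representation of $\GL(L'_j/L'_{j-1})$ and $rk$ copies of its dual, and the rest is trivial. This contributes $-(r-j+1)k$, as required.
\end{proof}

\subsection{Unramified components of the residual representation}
Let $\omega$ be the central character of $\mu$.

\begin{cor}\label{local}
Let $v$ be a good place for $\pi$ with $\omega_v=1$. Then $J(\cE_v)$ has finite length, and each of its irreducible subquotients $\sigma\boxtimes\sigma'$ has the following properties.
\begin{enumerate}
\item $\sigma$ is spherical with eigenvalues $c_v(\psi')$.
\item $V'_v$ is split, and $\sigma'$ is a subquotient of an unramified principal series with eigenvalues $c_v(\mu[d+k])$.
\item $\displaystyle\Pf(\cE_v)=(-1)^{rk/2}\,\Pf(\sigma)\,\Pf(\sigma')\prod_{j=k/2+1}^{k}\Delta_v(\mu\ab^{s_j})$.
\end{enumerate}
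\end{cor}
\begin{proof}
The multiset $c_v(\mu)$ is self-dual, has even size and has product $1$. So it has the form $\{\chi_i(\varpi_v)^{\pm1}\}_{i\leq r}$ with the $\chi_i$ unramified. Hence $\cE_v$ is a subquotient of $I$ for a suitable spherical $\sigma$ with eigenvalues $c_v(\psi')$. Proposition \ref{jacquet} gives the finite length, (1) and (2).

For (3), note that $\Pf(\sigma)\Pf(I')=\Pf(\sigma^\epsilon)\Pf(I'^\epsilon)$. The eigenvalues of $\chi_i(\det_D)$ are those of $\chi_i(\det_{D-k})$ together with the numbers $\chi_i(\varpi_v)q_v^{\pm s_j}$ for $k/2<j\leq k$. For fixed $j$, these contribute $(-1)^r\Delta_v(\mu\ab^{s_j})$ to $\Pf(I)$.
\end{proof}

\section{Proofs of the main results}

\subsection{Cuspidal data in the Fourier coefficient}
We keep the notation of the last section. The coefficient $\cF=\cF(\fn,f)$ gives smooth functions of uniform moderate growth on $[H]$. We do not need to know that they are automorphic forms.

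\begin{lem}\label{cusp}
There is a representation $I_U\boxtimes I_{V'}$ of $H(\A)$, induced from a cuspidal representation of a Levi subgroup, such that
\[
\mathrm{Hom}_{H(F_v)}\bigl(J(\cE_v),\ I_{U,v}\boxtimes I_{V',v}\bigr)\neq0\quad\text{for all finite }v.
\]
\end{lem}
\begin{proof}
By Proposition \ref{nonzero}, there is a standard parabolic subgroup $R$ of $H$ such that the constant term $(\cF\varphi)_R$ is nonzero for some $\varphi\in\cE$. Take $R$ minimal. Let $M$ be its Levi factor, and write $M(\A)=M(\A)^1\times A_M$ as usual. By minimality these constant terms are cuspidal on $M(\A)^1$, hence rapidly decreasing there. So there is an irreducible cuspidal representation $\varrho$ of $M(\A)^1$ for which the functions
\[
a\longmapsto\int_{M(F)\backslash M(\A)^1}(\cF\varphi)_R(xa)\,\overline{\xi(x)}\,dx\qquad(\varphi\in\cE,\ \xi\in\varrho)
\]
span a nonzero translation-invariant space $\mathcal C\subset C^\infty(A_M)$.

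Let $v$ be as in Corollary \ref{local}. The Jacquet module of $J(\cE_v)$ along $R$ has finite length. So the split centre of $M(F_v)$ acts on it through a finite-dimensional algebra. An element of this centre acts on $\mathcal C$ by a scalar times the translation by its image in $A_M$. These images form a lattice $\Lambda_v$. Hence the translations by $\Lambda_v$ span a finite-dimensional algebra of operators on $\mathcal C$.

Take two such places $v,w$ of different residue characteristics. Then $\Lambda_v\Lambda_w$ is dense in $A_M$, so $\mathcal C$ is finite-dimensional. Choose a one-dimensional quotient of the $A_M$-module $\mathcal C$. It gives a nonzero invariant pairing between the constant terms $(\cF\varphi)_R$ and a twist of $\varrho^\vee$ by a character of $A_M$. The lemma follows by Frobenius reciprocity.
\end{proof}

\begin{lem}\label{twist}
Let $\phi$ and $\phi'$ be of the form \eqref{orth}. Suppose that $\phi\boxplus\phi\omega=\phi'\boxplus\phi'\omega$, where $\omega^2=1$. Then $p_v(\phi)\doteq p_v(\phi')$ on the set of finite places at which $\omega_v=1$ and $\phi$ is unramified.
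\end{lem}
\begin{proof}
The sums \eqref{orth} form a free commutative monoid. A basis consists of the cuspidal representations of orthogonal type, and the sums $\rho\boxplus\rho^\vee$ with $\rho$ cuspidal and not of orthogonal type. Twisting by $\omega$ permutes this basis. The hypothesis says that each orbit has the same total multiplicity in $\phi$ and $\phi'$. So it suffices to prove $p_v(\beta\omega)\doteq p_v(\beta)$ for a basis element $\beta$.

This is clear unless $\beta$ is cuspidal of even degree. In that case, twist $\pi_\beta$ by the composite of $\omega$ with the spinor norm. The result has parameter $\beta\omega$, and it agrees with $\pi_\beta$ wherever $\omega_v=1$. Now apply Proposition \ref{simple}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use induction on $\dim V$. By \eqref{ind}, we may assume that $\pi$ is cuspidal and $V\not\cong\Hy$. Let $\psi$ be its parameter, and let $\Sigma$ be the set of good places for $\pi$ that lie in $\Sigma(\psi)$. At the other good places both sides vanish. So we may assume that $\Sigma\neq\emptyset$. Then all $\mu_a$ have even degree. If $\psi$ is simple, the theorem follows from Corollary \ref{simple2}.

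Otherwise write $\psi=\psi'\boxplus\mu[d]$ with $d$ maximal and $k>0$. Take $\cE$, $U$ and $V'$ as above. For $v\in\Sigma$ we have $\omega_v=1$: either $\mu$ is of symplectic type, or $c_v(\mu)\subset c_v(\psi)$ does not contain $-1$.

Write the representations of Lemma \ref{cusp} as $I_U=\rho\rtimes\pi_U$ and $I_{V'}=\rho'\rtimes\pi_{V'}$, with $\pi_U$ and $\pi_{V'}$ cuspidal. Let $\phi_U$ and $\phi_{V'}$ be the transfers of $I_U$ and $I_{V'}$. At every place of Corollary \ref{local}, the representation $I_{U,v}\boxtimes I_{V',v}$ has a constituent $\sigma\boxtimes\sigma'$ as described there. So Lemma \ref{split} gives
\begin{equation}\label{param}
\phi_U\boxplus\phi_U\omega=\psi'\boxplus\psi'\omega,\qquad
\phi_{V'}\boxplus\phi_{V'}\omega=\mu[d+k]\boxplus(\mu\omega)[d+k].
\end{equation}
In particular, at every $v\in\Sigma$ both transfers are unramified, with $c_v(\phi_U)=c_v(\psi')$ and $c_v(\phi_{V'})=c_v(\mu[d+k])$.

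By Corollary \ref{local} (1), every $v\in\Sigma$ is good for $\pi_U$. Since $\dim U=k<\dim V$, the induction hypothesis, \eqref{ind} and Lemma \ref{twist} give
\[
\Pf(I_{U,v})\doteq p_v(\phi_U)\doteq p_v(\psi')\qquad(v\in\Sigma).
\]

By \eqref{param}, the cuspidal summands of $\phi_{V'}$ have distinct real exponents, all congruent modulo $\Z$. Every simple discrete parameter has a summand of exponent $0$ or $1/2$. So the parameter of $\pi_{V'}$ is zero, or of the form $\mu[a]$ or $(\mu\omega)[a]$. Corollary \ref{simple2}, \eqref{ind} and Lemma \ref{twist} give
\[
\Pf(I_{V',v})\doteq p_v(\phi_{V'})\doteq p_v(\mu[d+k])\doteq p_v(\mu[d])\prod_{j=1}^{k/2}\Delta_v(\mu\ab^{s_j})\qquad(v\in\Sigma).
\]

Insert these two formulas in Corollary \ref{local} (3), and compare with Proposition \ref{residue} (1). We obtain
\[
\Pf(\pi_v)\prod_{j=1}^k\Delta_v(\mu\ab^{s_j})\ \doteq\ \Pf(\cE_v)\ \doteq\ p_v(\psi')\,p_v(\mu[d])\prod_{j=1}^k\Delta_v(\mu\ab^{s_j})\qquad(v\in\Sigma).
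\]
The common factor is nonzero by \eqref{JS}. Hence $\Pf(\pi_v)\doteq p_v(\psi)$. \qed

\subsection{Proof of Theorem \ref{AMF}}
If $\Sigma(\psi)$ is empty, the theorem is \eqref{Arthur} together with Proposition \ref{packets} (2). Suppose that it is not empty. By Proposition \ref{packets}, each $v\in\Sigma(\psi)$ is good for every summand of $\cA_{2,\psi}$. So Theorem \ref{main} gives $\cA_{2,\psi}=\cA^+\oplus\cA^-$, where the summands of $\cA^\pm$ have Pfaffian $\pm p_v(\psi)$ at all $v\in\Sigma(\psi)$.

Conjugation by the rational element $\epsilon$ exchanges $\cA^+$ and $\cA^-$, and it preserves all local orbits. By \eqref{Arthur}, the summands of each space therefore map bijectively onto the multiset $\Pi^0_\psi(\varepsilon_\psi)$. Outside $S$, a summand is determined by its local orbits and its Pfaffians. \qed

\subsection{Proof of Corollary \ref{cor}}
Part (1) is immediate from Theorem \ref{main}, because eigenvalues and Pfaffians determine Satake parameters.

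For (2), write $\phi_{\pi_1}\boxplus\phi_{\pi_2}=\phi_0\boxplus\rho\boxplus\rho^\vee$, where $\phi_0$ is a sum of distinct cuspidal representations of orthogonal type. By \cite{Ar1}, $\phi_0$ is the parameter of a discrete representation $\pi_0$ of a quasi-split group. Let $\pi$ be an irreducible constituent of $\rho\rtimes\pi_0$. It is automorphic and has the required eigenvalues. By Theorem \ref{main},
\[
\Pf(\pi_v)\doteq p_v(\phi_{\pi_1})\,p_v(\phi_{\pi_2})\doteq\Pf(\pi_{1,v})\,\Pf(\pi_{2,v})
\]
outside a finite set of places. So $\pi$ or $\pi^\epsilon$ has the required Satake parameters.

For (3), call a family $c$ of Satake parameters, given at almost all places, \emph{automorphic} if it belongs to an automorphic representation of the quasi-split group. By \cite{L} and (2), this property is preserved by the $L$-embeddings of Levi subgroups and of elliptic endoscopic groups. Their inductive definition then shows that the stable distributions $S_{\disc,c}$ vanish unless $c$ is automorphic. By \cite[Lemma 3.3.1]{Ar1}, the same holds for the $c$-part $I^G_{\disc,c}$ of the discrete trace formula of $G$.

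Suppose that the family $c$ of some automorphic representation of $G$ is not automorphic. By induction on the rank and the global Jacquet--Langlands correspondence \cite{BR}, $c$ does not come from a proper Levi subgroup of $G$. So the representation is cuspidal, and $I^G_{\disc,c}$ is the trace on a nonzero space of cusp forms. This is a contradiction. \qed

\end{document}
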